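# Using One Invariant to Obtain a Simpler Width-Independent, Parallel Positive SDP Solver

Claude

*Autonomous unpublished manuscript*

## Abstract

Allen-Zhu, Lee and Orecchia [1] proved that packing and covering semidefinite programs can both be solved within a factor $1\pm O(\varepsilon)$ in $O(\log n\cdot\log(nm/\varepsilon)/\varepsilon^3)$ parallelizable iterations. Their proof combines a new matrix inequality with gradient descent, mirror descent and martingale concentration. Later proofs are shorter, but they solve a decision problem by a regret analysis and then search for the optimal value.

We give a short, self-contained proof, with a deterministic algorithm that needs $O(\log n\cdot\log(nm)/\varepsilon^2)$ iterations. The algorithm repeats the update $x_i\leftarrow x_i\,(A_i\bullet\Psi^{p-1})^{-1/(p-1)}$, where $\Psi=\sum_i x_iA_i$. This is the matrix form of an iteration due to Arimoto. We observe that it preserves the inequality $\operatorname{Tr}(\Psi^p)\le\mathbf 1^Tx$. This invariant gives packing feasibility and a small duality gap, and the AM–GM inequality gives covering feasibility.

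## 1 Introduction

Semidefinite programs (SDPs) with positive semidefinite (PSD) data admit approximate parallel solvers that are *width-independent*: their iteration counts do not depend on the magnitudes of the input entries. The analyses of these solvers are delicate, because several monotonicity properties of scalars fail for matrices. This paper gives an analysis in which non-commutativity enters through one elementary inequality.

**Positive SDP.** For nonzero $m\times m$ PSD matrices $\mathbf A=(A_1,\dots,A_n)$, consider the dual pair

$$\text{Packing SDP:}\quad \max_{x\ge0}\Big\{\mathbf 1^Tx:\ \sum_{i=1}^n x_iA_i\preceq I\Big\},\tag{1.1}$$

$$\text{Covering SDP:}\quad \min_{Y\succeq0}\big\{\operatorname{Tr}(Y):\ A_i\bullet Y\ge1\ \ \forall i\in[n]\big\}.\tag{1.2}$$

Here $A\bullet B=\operatorname{Tr}(AB)$, and $\mathsf{OPT}$ denotes the common optimal value. As in [1], the spectral norms $\|A_i\|$ are available to the algorithm, and the input is scaled so that $\min_i\|A_i\|=1$. Logarithms are natural, and inside $O(\cdot)$ they are taken to be at least $1$.

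**History.** Luby and Nisan [13] gave the first width-independent parallel solver for positive linear programs (LPs), and Jain and Yao [8] gave the first for positive SDPs. Allen-Zhu, Lee and Orecchia [1, Theorem 3.4] then reduced the iteration count to $O(\log n\cdot\log(nm/\varepsilon)/\varepsilon^3)$. Their algorithm solves both programs with constant probability, and each iteration has depth $O(\log^2(nm)/\varepsilon)$.

The simplest later proofs known to us are the following two.

- Peng, Tangwongsan and Zhang [15] reduce to a decision problem by binary search and discard matrices of large trace. They then control the spectrum by induction, using the matrix multiplicative weights regret theorem [3].
- Jambulapati, Li and Tian [10], building on the LP solver of [14], solve a Schatten-norm decision problem. They show by Taylor expansion that a potential is monotone, and obtain the dual solution from an entropic regret bound.

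| Paper | Problem solved by one run | Number of iterations |
|---|---|---|
| [8] | optimization | $\log^{14}(nm)/\varepsilon^{13}$ |
| [1] | optimization | $\log n\cdot\log(nm/\varepsilon)/\varepsilon^3$ |
| [15] | decision | $\log^2(nm)/\varepsilon^3$ |
| [10] | decision | $\log m\cdot\log(nm/\varepsilon)/\varepsilon^2$ |
| **[this paper]** | optimization | $\log n\cdot\log(nm)/\varepsilon^2$ |

Table 1: Width-independent solvers for positive SDPs. A rate of $\widetilde O(\varepsilon^{-2})$ was also announced in [1] and stated in [9]. The arXiv version of [9] reports an error in the iteration bound for its mixed packing-covering algorithm. For positive LPs, a rate of $\widetilde O(\varepsilon^{-1})$ is now known [6].

**This Paper.** Theorem 3.4 of [1] is phrased in terms of its authors' own procedure. We prove all of its guarantees for a different procedure, `PowerSolver`, which saves a factor $1/\varepsilon$ in the iteration count and needs no randomness. The proof uses no binary search, gradient truncation, Taylor expansion or regret bound. Its tools are the triangularization of a matrix and the Cauchy–Schwarz, Jensen, Hölder and AM–GM inequalities.

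**Our Techniques.** Let $\Psi=\sum_ix_iA_i$ and $v_i=A_i\bullet\Psi^{p-1}$, where $p\approx\log(nm)/\varepsilon$.

*Known ingredients.* Schatten norms were used for packing in [10]. For diagonal matrices, the update $x_i\leftarrow x_iv_i^{-1/(p-1)}$ is, up to normalization, Arimoto's algorithm for the random coding exponent [2].

The work closest to ours is that of Chu and Li [4], who recently analyzed the matrix form of this update for computing Petz–Rényi capacities. They prove an $\widetilde O(1/T)$ bound on the objective error using a Hessian condition, a convex-conjugate surrogate and relatively smooth mirror descent. We use none of these.

Our covering argument telescopes a product and then averages, as in the John ellipsoid algorithm of Cohen, Cousins, Lee and Yang [5]. Both [1] and [15] also deduce covering feasibility from the bounded growth of $x_i$.

*What is new.* Our contribution is the invariant and the resulting primal-dual analysis. If each $x_i$ is multiplied by a factor $r_i\ge0$, however large or small, the new matrix $\Psi'$ satisfies

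$$\operatorname{Tr}(\Psi'^{\,p})\le\sum_i r_i^p\,x_iv_i .$$

Arimoto's factors solve $r_i^pv_i=r_i$, so the right-hand side is exactly the new objective value. Hence $\operatorname{Tr}(\Psi^p)\le\mathbf 1^Tx$ after every step. We never compare the gradients at two different points, which is where the false monotonicity statements discussed in [1, Section 2] arise.

### 1.1 Roadmap

Section 2 proves the matrix inequality above, and Section 3 states the algorithm and the theorem. Section 4 proves the invariant. Sections 5 and 6 derive the packing and covering guarantees. Appendix A gives an implementation with nearly-linear work.

## 2 Two Inequalities in Matrix Algebra

Throughout, $p\ge2$ is a power of two. The first lemma is the elementary case of the Lieb–Thirring inequality [12], familiar from proofs of the Golden–Thompson inequality [16]. Its proof goes through a special case of Weyl's inequality [17].

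**Lemma 2.1.** *For real symmetric matrices $R$ and $G$ of the same size, $\operatorname{Tr}\big((RG)^p\big)\le\operatorname{Tr}(R^pG^p)$.*

*Proof.* Let $X=RG$ and let $\ell\ge1$ be an integer. Choose a complex orthonormal basis $(u_j)$ in which $X$ is triangular, so that its eigenvalues are $\lambda_j=u_j^*Xu_j$. Then

$$|\lambda_j|^{2\ell}\le\|Xu_j\|^{2\ell}=(u_j^*X^TXu_j)^\ell\le u_j^*(X^TX)^\ell u_j .$$

The first step is Cauchy–Schwarz. The last is Jensen's inequality for $t\mapsto t^\ell$, applied in an eigenbasis of the PSD matrix $X^TX=GR^2G$. Summing over $j$ and using cyclicity of the trace gives

$$\operatorname{Tr}\big((RG)^{2\ell}\big)\le\operatorname{Tr}\big((GR^2G)^\ell\big)=\operatorname{Tr}\big((R^2G^2)^\ell\big).$$

Since $R^2$ and $G^2$ are again symmetric, we may apply this $\log_2p$ times. ∎

We use Lemma 2.1 in the following form. For commuting matrices, this is the usual Jensen step in the derivation of multiplicative updates (see, for example, [11]).

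**Lemma 2.2** (Reweighting). *Let $B_1,\dots,B_n\succeq0$ and $\Psi=\sum_iB_i$. For all $r_1,\dots,r_n\ge0$,*

$$\operatorname{Tr}\Big(\big(\textstyle\sum_ir_iB_i\big)^p\Big)\le\sum_ir_i^p\;B_i\bullet\Psi^{p-1}.$$

*Proof.* Define the block matrices $W=[B_1^{1/2}\ \cdots\ B_n^{1/2}]$ and $R=\operatorname{diag}(r_1I,\dots,r_nI)$. Then $WW^T=\Psi$, $WRW^T=\sum_ir_iB_i$ and $WR^pW^T=\sum_ir_i^pB_i$. Let $G=W^TW$, so that $G^p=W^T\Psi^{p-1}W$. By cyclicity and Lemma 2.1,

$$\operatorname{Tr}\big((WRW^T)^p\big)=\operatorname{Tr}\big((RG)^p\big)\le\operatorname{Tr}(R^pG^p)=(WR^pW^T)\bullet\Psi^{p-1}.\qquad∎$$

## 3 Our Algorithm

---

**Algorithm 1** `PowerSolver`$(\mathbf A,\varepsilon)$

**Input:** PSD matrices $A_1,\dots,A_n$ with $\min_i\|A_i\|=1$, and $\varepsilon\in(0,1/10]$.

1. Let $p$ be the least power of two with $p\ge\log(2nm)/\varepsilon$, and let $T\leftarrow\lceil p\log(2n)/\varepsilon\rceil$.
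2. $x_i^{(0)}\leftarrow\dfrac1{2n\|A_i\|}$ for all $i\in[n]$.
3. **for** $k\leftarrow0$ **to** $T-1$, with $\Psi_k:=\sum_ix_i^{(k)}A_i$, **do** for all $i$ in parallel:
4. &emsp; Compute any $v_i^{(k)}$ with $A_i\bullet\Psi_k^{p-1}\le v_i^{(k)}\le e^{\varepsilon}\,A_i\bullet\Psi_k^{p-1}$.
5. &emsp; $x_i^{(k+1)}\leftarrow x_i^{(k)}\cdot\big(v_i^{(k)}\big)^{-1/(p-1)}$.
6. **return** $\displaystyle x=\frac1T\sum_{k=0}^{T-1}\frac{x^{(k)}}{(\mathbf 1^Tx^{(k)})^{1/p}}$ and $\displaystyle Y=\frac{e^{2\varepsilon}}T\sum_{k=0}^{T-1}\Psi_k^{p-1}$.

---

**Remark 3.1** (Matrix Powers). Line 4 can be carried out exactly. Form $\Psi_k$, compute $\Psi_k^{p-1}=\Psi_k\Psi_k^2\Psi_k^4\cdots\Psi_k^{p/2}$ with $O(\log p)$ matrix products, and take the $n$ inner products in parallel. An iteration then has polynomial work and depth $O(\log(nm)\log p)$, which is at most $O(\log^2(nm)/\varepsilon)$. We count a scalar power as one operation, just as the scalar exponentials in [1] are counted. The slack $e^\varepsilon$ in Line 4 is used only in Appendix A.

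> **Theorem 3.2** (Positive SDP). *For every choice of the values allowed in Line 4, the output $(x,Y)$ of* `PowerSolver`$(\mathbf A,\varepsilon)$ *satisfies the following.*
>
> - *$x$ is feasible for (1.1), and $\mathbf 1^Tx\ge(1-3\varepsilon)\mathsf{OPT}$.*
> - *$Y$ is feasible for (1.2), and $\operatorname{Tr}(Y)\le(1+4\varepsilon)\mathsf{OPT}$.*
>
> *There are $T=O(\log n\cdot\log(nm)\cdot\varepsilon^{-2})$ iterations, and each can be implemented deterministically in depth $O(\log^2(nm)/\varepsilon)$.*

## 4 The Invariant

**Lemma 4.1.** *The iteration is well defined, and for every $k=0,\dots,T$:*

*(a) $0<x_i^{(k)}\le1/\|A_i\|$ for all $i\in[n]$;*

*(b) $\operatorname{Tr}(\Psi_k^p)\le\mathbf 1^Tx^{(k)}$.*

*Proof.* For $k=0$, part (a) is immediate. For (b), note that $\|\Psi_0\|\le1/2$, that $2^p\ge2nm$, and that some $A_i$ has norm $1$. Thus

$$\operatorname{Tr}(\Psi_0^p)\le m2^{-p}\le\frac1{2n}\le\mathbf 1^Tx^{(0)}.$$

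Now suppose that $x^{(k)}>0$, and write $x_i$ and $v_i$ for $x_i^{(k)}$ and $v_i^{(k)}$. Lemma 2.2 with $B_i=x_iA_i$, together with Line 4, gives

$$\operatorname{Tr}\Big(\big(\textstyle\sum_ir_ix_iA_i\big)^p\Big)\le\sum_ir_i^p\,x_iv_i\qquad\text{for all }r\ge0.\tag{4.1}$$

For (a), take $r$ to be the $i$-th unit vector. Then $x_i^p\|A_i\|^p\le x_i^p\operatorname{Tr}(A_i^p)\le x_iv_i$. Since $\|A_i\|\ge1$, we get $v_i\ge(x_i\|A_i\|)^{p-1}>0$. So Line 5 is well defined and gives $0<x_i^{(k+1)}\le1/\|A_i\|$.

For (b), take $r_i=v_i^{-1/(p-1)}$. Then $r_ix_i=x_i^{(k+1)}$ and $r_i^pv_i=r_i$, so (4.1) reads $\operatorname{Tr}(\Psi_{k+1}^p)\le\mathbf 1^Tx^{(k+1)}$. ∎

## 5 Convergence Analysis for Packing SDP

Lemma 4.1.b shows that each rescaled iterate is feasible, and that its value nearly pays for the corresponding term of $Y$.

**Lemma 5.1.** *The output $x$ is feasible for (1.1), and $\operatorname{Tr}(Y)\le e^{3\varepsilon}\,\mathbf 1^Tx$.*

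*Proof.* Fix $k$, and let $s=\mathbf 1^Tx^{(k)}$ and $z=x^{(k)}/s^{1/p}$. By Lemma 4.1.b, the eigenvalues $\lambda_1,\dots,\lambda_m\ge0$ of $\Psi_k$ satisfy $\sum_j\lambda_j^p\le s$.

In particular every $\lambda_j\le s^{1/p}$, which means that $\sum_iz_iA_i\preceq I$. Moreover, by Hölder's inequality and $m^{1/p}\le e^\varepsilon$,

$$\operatorname{Tr}(\Psi_k^{p-1})=\sum_j\lambda_j^{p-1}\le m^{1/p}s^{1-1/p}\le e^\varepsilon\,\mathbf 1^Tz .$$

Averaging both conclusions over $k=0,\dots,T-1$ proves the lemma. ∎

## 6 Convergence Analysis for Covering SDP

By Lemma 4.1.a, no coordinate grows by more than a factor $2n$ over the whole run. Its feedback values therefore cannot be small on average.

**Lemma 6.1.** *The output $Y$ is feasible for (1.2).*

*Proof.* The matrix $Y$ is a positive combination of PSD matrices. Fix $i\in[n]$. By AM–GM, Line 5, Lemma 4.1.a and the choice of $T$, in this order,

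$$\frac1T\sum_{k=0}^{T-1}v_i^{(k)}\ \ge\ \Big(\prod_{k=0}^{T-1}v_i^{(k)}\Big)^{1/T}=\Big(\frac{x_i^{(0)}}{x_i^{(T)}}\Big)^{(p-1)/T}\ge\ (2n)^{-(p-1)/T}\ \ge\ e^{-\varepsilon}.\tag{6.1}$$

Line 4 gives $A_i\bullet\Psi_k^{p-1}\ge e^{-\varepsilon}v_i^{(k)}$. Hence $A_i\bullet Y\ge e^{2\varepsilon}\cdot e^{-\varepsilon}\cdot e^{-\varepsilon}=1$. ∎

*Proof of Theorem 3.2.* Both outputs are feasible by Lemmas 5.1 and 6.1. Duality and Lemma 5.1 then give

$$\mathbf 1^Tx\le\mathsf{OPT}\le\operatorname{Tr}(Y)\le e^{3\varepsilon}\,\mathbf 1^Tx .$$

The approximation bounds follow because $e^{-3\varepsilon}\ge1-3\varepsilon$, and $e^{3\varepsilon}\le1+4\varepsilon$ for $\varepsilon\le1/10$. The iteration count follows from $p<2\log(2nm)/\varepsilon$, and the depth bound is Remark 3.1. ∎

# Appendix

## A Nearly-Linear Work

Theorem 3.2 does not depend on this appendix. The discussion in [1] also provides nearly-linear work per iteration for factored inputs. We recover this with the random projection technique of [3, 15].

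**Proposition A.1.** *Suppose that $A_i=Q_iQ_i^T$, where each $Q_i$ has at most $m$ columns. Let $N$ be $m$ plus the total number of nonzero entries in the $Q_i$. Then each iteration can be implemented with depth $O(\log^2(nm)/\varepsilon)$ and work $\widetilde O(N/\varepsilon^3)$, and the whole run succeeds with probability at least $0.99$.*

*Proof.* We use the Gaussian form of the Johnson–Lindenstrauss lemma [7]. There is an absolute constant $c>0$ with the following property. If $\Pi$ has $d$ columns and independent $\mathcal N(0,1/d)$ entries, then each fixed row vector $a$ satisfies

$$e^{-\varepsilon/2}\|a\|^2\le\|a\Pi\|^2\le e^{\varepsilon/2}\|a\|^2$$

with probability at least $1-2e^{-c\varepsilon^2d}$.

Delete all zero columns of the $Q_i$. In iteration $k$, let

$$W=\Big[\sqrt{x^{(k)}_1}\,Q_1\ \cdots\ \sqrt{x^{(k)}_n}\,Q_n\Big],\qquad S=(WW^T)^{p/2-1}W .$$

Then $SS^T=\Psi_k^{p-1}$, so $A_i\bullet\Psi_k^{p-1}=\|Q_i^TS\|_F^2$. Draw a fresh $\Pi$ and set

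$$Z_k=S\Pi,\qquad v_i^{(k)}=e^{\varepsilon/2}\|Q_i^TZ_k\|_F^2 .$$

Take $d=\Theta(\log(nmT)/\varepsilon^2)$. By a union bound, with probability at least $0.99$ the estimate above holds in every iteration for all rows of $S$ and of the matrices $Q_i^TS$. In this event, the values $v_i^{(k)}$ satisfy Line 4.

Computing $Z_k$ and all $Q_i^TZ_k$ takes $p$ rounds of sparse multiplication, each with work $O(Nd)$ and depth $O(\log(nm))$. Summing the squares adds depth $O(\log(md))$. The stated bounds follow.

Finally, the covering solution can be returned in factored form as

$$\widetilde Y=\frac{e^{3\varepsilon/2}}T\sum_{k=0}^{T-1}Z_kZ_k^T .$$

Indeed, $A_i\bullet\widetilde Y=\frac{e^{\varepsilon}}T\sum_kv_i^{(k)}\ge1$ by (6.1). The estimate for the rows of $S$ gives $\operatorname{Tr}(\widetilde Y)\le\operatorname{Tr}(Y)$. ∎
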